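# Asymptotics for small solutions of a cubic Klein–Gordon equation with a resonant quadratic term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small solutions of the one-dimensional Klein–Gordon equation with a focusing cubic term and a localized quadratic term, with no nonresonance assumption. In the absence of the cubic term, a resonance is known to slow the decay by a logarithm along two rays. We prove that the cubic term removes this loss: solutions decay like $t^{-1/2}$ for all time. On the resonant rays, the envelope of $t^{1/2}u$ is close to a periodic function of $\log t$ whose maximum does not depend on the size of the data. The proof splits a self-similar factor off the sine-Gordon scattering matrix of the solution.

## 1. Introduction

### 1.1. Background

We consider real solutions of
$$\partial_t^2u-\partial_x^2u+u=\alpha(x)u^2+(\beta+\beta_1(x))u^3,\qquad x\in\mathbb R,\tag{1.1}$$
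where $\beta$ is constant and $\alpha,\beta_1$ are localized. This is a standard model for the radiation around a kink or soliton whose linearized operator has a threshold resonance. Examples are the $\phi^4$ kink and the cubic Klein–Gordon soliton.

When $\alpha=\beta_1=0$, small localized solutions decay like $t^{-1/2}$ and acquire a logarithmic phase [8, 14]. For bounded $x$ they oscillate like $t^{-1/2}e^{\pm it}$. The quadratic term is therefore a source of size $1/t$ and time frequency $2$. It emits waves of wave number $\pm\sqrt3$ along the rays $x=\pm\frac{\sqrt3}2t$, with strength proportional to $\hat\alpha(\pm\sqrt3)$, where $\hat\alpha(\xi)=\int\alpha e^{-i\xi x}dx$.

Lindblad, Lührmann and Soffer [13] discovered this resonance and treated two cases. If $\hat\alpha(\sqrt3)=0$, solutions decay like $t^{-1/2}$. If $\hat\alpha(\sqrt3)\ne0$ and the cubic terms are absent, the rate on the two rays is in general $t^{-1/2}\log t$. The second result was extended to non-generic potentials in [12].

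The global results that allow a constant-coefficient cubic term avoid the resonance, either by vanishing at zero frequency [10] or by a cancellation in the quadratic term [15]. For the cubic Klein–Gordon soliton, where both effects are present, Lührmann and Schlag [16] obtain decay with a logarithmic loss up to exponentially long times. For the related problem with an internal mode, the recent global result [3] requires the non-localized term to be quartic. To our knowledge, global dispersive decay for (1.1) has remained open when $\beta\,\hat\alpha(\sqrt3)\neq0$. The obstacle is that the resonant wave has size $\epsilon^2t^{-1/2}\log t$, so it stops being small, relative to $t^{-1/2}$, when $\log t\sim\epsilon^{-2}$.

Our strategy comes from Stewart's work on the Ablowitz–Ladik equation [17]. Near the frequencies where ordinary modified scattering fails, Stewart removes a self-similar object whose parameters are read off from the solution. The remainder is then shown to be more regular than scaling predicts. We carry this out multiplicatively, for a scattering matrix, which allows the self-similar part to be large.

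### 1.2. Main result

Let $\alpha,\beta_1,u_0,u_1$ be real, smooth and supported in $|x|\le L-3$. It is convenient to prescribe the data at time $L$:
$$(u,\partial_tu)|_{t=L}=\epsilon(u_0,u_1).$$
Write $t=\rho\cosh y$ and $x=\rho\sinh y$. The resonant rays are $y=\pm\theta_*$, where $\cosh\theta_*=2$. For $\beta>0$, put
$$A=|\hat\alpha(\sqrt3)|/\sqrt{6\beta}.$$

**Theorem 1.** *Let $\beta>0$. There are $\epsilon_0,\delta>0$ such that for $\epsilon\le\epsilon_0$ the solution of (1.1) is global and satisfies*
$$|u(t,x)|\le C(A,\beta)\,t^{-1/2},\qquad t\ge L.\tag{1.2}$$

*Away from the resonant rays there is modified scattering. There is a function $f_\infty$ such that, locally uniformly in $y\neq\pm\theta_*$,*
$$u=\rho^{-1/2}\operatorname{Re}\Big(f_\infty(y)e^{i\rho-\frac{3i\beta}8|f_\infty(y)|^2\log\rho}\Big)+O(t^{-1/2-\delta}).\tag{1.3}$$
*Moreover,*
$$|f_\infty(0)|=\frac{\epsilon}{\sqrt{2\pi}}\Big|\int(u_0+iu_1)\,dx\Big|+O(\epsilon^{3/2}).\tag{1.4}$$

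*On the resonant rays, for each $t\geq L$ there are $\psi_\pm\in\mathbb R$ such that*
$$u\big(s,\pm\tfrac{\sqrt3}2s\big)=t^{-1/2}\big(\mathcal A(t)\cos(s/2+\psi_\pm)+O(\epsilon^\delta)\big),\qquad t\le s\le t+4\pi.\tag{1.5}$$
*Here $\nu_0=\frac{3\beta}8|f_\infty(0)|^2$ and*
$$\mathcal A(t)^2=-\frac8{3\pi\beta}\log\Big(1-\frac{A^2}{1+A^2}\sin^2\big(\tfrac12\nu_0\sqrt{1+A^2}\,\log t\big)\Big).$$

There is no restriction on the size of $\alpha$. For $\log t\ll\epsilon^{-2}$ we have $\mathcal A(t)\approx\frac{1}{8\sqrt\pi}|\hat\alpha(\sqrt3)||f_\infty(0)|^2\log t$, the logarithmic growth found in [13]. This growth later reverses. If $\int(u_0+iu_1)\neq0$, then
$$\limsup_{t\to\infty}\,t\,\big|u\big(t,\pm\tfrac{\sqrt3}2t\big)\big|^2=\frac8{3\pi\beta}\log(1+A^2)+O(\epsilon^\delta).$$
Thus in the resonant case the constant in (1.2) cannot tend to zero with $\epsilon$. We do not treat $\beta<0$, or equations with a linear potential.

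### 1.3. Idea of the proof

After rescaling, (1.1) is the sine-Gordon equation with a localized source and a quintic source. We follow its scattering matrix $S(t,\theta)\in SU(2)$, where $\theta$ is the rapidity. The evolution law for $S$ is classical [11]. Its use for long-time asymptotics of non-integrable equations is due to Deift and Zhou [7]. To recover $u$ from $S$ we use nonlinear steepest descent [6] in its $\bar\partial$ form [9]; see [4, 5] for the unperturbed sine-Gordon equation.

*Step 1: The solution near the origin.* The contribution of the localized source to the reflection coefficients is analytic, and it is outgoing at bounded $x$. This shows that $u$ is locally a slowly modulated oscillation of frequency $1$. No regularity at the resonant frequency is needed for this step.

*Step 2: The nonresonant frequencies.* Integration by parts in time then bounds $S$ in $H^\sigma$, for some $\sigma>1/2$, away from $\pm\theta_*$. This determines the amplitude and logarithmic phase of $u(t,0)$.

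*Step 3: The self-similar factor.* Near $\theta_*$ we write $S=GR$, where $R$ is an explicit self-similar factor, and prove that $G$ is bounded in $H^\sigma$. At $\theta_*$, the matrix $R$ describes a uniform rotation in $\log t$. The source drives this rotation and the logarithmic phase of $u(t,0)$ detunes it. Both effects are proportional to $\nu_0$, so the largest amplitude depends only on their ratio $A$.

### 1.4. Organization of the paper

Section 2 contains notation and the direct scattering theory. Section 3 recovers $u$ from $S$, and Section 4 studies $R$. In Section 5 we reduce Theorem 1 to estimates for $S$ by a bootstrap. Sections 6, 7 and 8 carry out the three steps above.

## 2. Preliminaries

### 2.1. Conventions and notation

Replacing $u$ by $\sqrt{6\beta}\,u$, we assume $\beta=1/6$. Then $A=|\hat\alpha(\sqrt3)|$. Put $c_0=(1+A^2)^{-1/2}$.

The conserved energy is coercive near zero. Hence $u$ is global and smooth, and $\|u\|_{H^1}+\|u_t\|_{L^2}\lesssim\epsilon$. We multiply $u$ by a smooth function of $t$ that vanishes for $t\le L-1$ and equals $1$ for $t\ge L$, and keep the name $u$. Then $u$ is supported in $|x|\le t-1$, and
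$$u_{tt}-u_{xx}+\sin u=F=F^{\rm loc}+F^{\rm far},\qquad F^{\rm far}=\sin u-u+u^3/6.$$
Here $F^{\rm loc}$ is supported in $|x|<L$ and equals $\alpha u^2+\beta_1u^3$ for $t\ge L$. Also $\|F(t)\|_{L^1}\lesssim\epsilon$.

Let $\gamma>0$ be a sufficiently small absolute constant. We write $f\lessapprox g$, or $f=\tilde O(g)$, if $|f|\lesssim t^{C\gamma}g$ with $C$ independent of $\gamma$. The exponent $\delta>0$ may decrease from line to line. We write $[f]_T=f(T')-f(T)$, where $1\le T\le T'\le2T$, and in estimates for such increments $t$ is replaced by $T$.

For functions of $\theta\in\mathbb R$, $\|f\|_p$ denotes the supremum of the $L^p$ norms over unit intervals. Fix $\varphi\in C_c^\infty(-\frac1{100},\frac1{100})$ with integral $1$. For $z=\theta+i\kappa$ with $0<\kappa\le1$, define
$$f^e(z)=\int\varphi(h)f(\theta+\kappa h)\,dh,\qquad \mathcal Df(z)=\frac1\kappa\iint_{|h|,|h'|<\frac1{100}}|f(\theta+\kappa h)-f(\theta+\kappa h')|\,dh\,dh'.$$
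Then $|\nabla f^e|\lesssim\mathcal Df$.

We say that $f$ is *of type $T$* if $|\partial_\theta^kf|\lesssim_k(T\cosh\theta)^k$ for all $k\geq0$. Let $J$ be an interval with $\frac1{20}\le|J|\le1$, and let $\omega_J=\max_J\cosh\theta$. Let $J'$ be $J$ shortened by $\frac1{100}$ at each end. For $f$ of type $T$, $1\le p\le\infty$ and $k\ge2$, interpolation gives
$$\|f'\|_{L^p(J)}\lesssim_kT\omega_J\|f\|_{L^p(J)}^{1-1/k},\qquad\|\mathcal Df(\cdot+i\kappa)\|_{L^p(J')}\lesssim_k\min(T\omega_J,\kappa^{-1})\|f\|_{L^p(J)}^{1-1/k}.\tag{2.1}$$

### 2.2. The scattering matrix

Let $\sigma_j$ be the Pauli matrices and $\sigma_\pm=\frac12(\sigma_1\pm i\sigma_2)$. For $\lambda=e^z$, put
$$\omega=\cosh z,\qquad\xi=\sinh z,\qquad\Theta=\omega t-\xi x,\qquad E=e^{i\Theta\sigma_3/2}.$$
We use $\lambda$ and $z$ interchangeably as arguments. The sine-Gordon Lax pair [1] is
$$U=-\tfrac i2\xi\sigma_3-\tfrac i4(u_t-u_x)\sigma_2+\tfrac i{4\lambda}(e^{iu\sigma_2}-I)\sigma_3,$$
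$$V=\tfrac i2\omega\sigma_3+\tfrac i4(u_t-u_x)\sigma_2+\tfrac i{4\lambda}(e^{iu\sigma_2}-I)\sigma_3.$$
A calculation gives $U_t-V_x+[U,V]=-\frac i4F\sigma_2$.

Let $\Psi_\pm$ solve $\Psi_x=U\Psi$ with $\Psi_\pm=E$ for $\pm x\ge t$. Let $m_\pm^{(1)},m_\pm^{(2)}$ be the columns of $m_\pm=\Psi_\pm E^{-1}$. The matrices $\Psi_\pm$ are holomorphic in $\lambda\ne0$ and belong to $SU(2)$ for real $\lambda$. They satisfy
$$\overline{\Psi_\pm(\bar\lambda)}=\Psi_\pm(-\lambda)=\sigma_2\Psi_\pm(\lambda)\sigma_2.\tag{2.2}$$
Define $S=\Psi_+^{-1}\Psi_-$. For real $\lambda$, write
$$S=\begin{pmatrix}a&-\bar b\\b&\bar a\end{pmatrix},\qquad r=\bar b/a,\qquad\tilde r=b/a.$$
For all $\lambda$, we have $a=\det(m_-^{(1)},m_+^{(2)})$. Note that $S(1)=I$.

Substitution shows that the reflected solution $u(t,-x)$ has Jost solutions and scattering matrix
$$\sigma_3(e^{-iu\sigma_2/2}\Psi_\mp)(t,-x,1/\lambda)\sigma_3,\qquad\sigma_3S(t,1/\lambda)^{-1}\sigma_3.\tag{2.3}$$
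Estimates for $\theta\le0$ therefore follow from those for $\theta\ge0$.

Solving the $x$-equation satisfied by $\partial_t\Psi_--V\Psi_-$, we find
$$\partial_t\Psi_-=V\Psi_--\frac i4\Psi_-\int_{-\infty}^xF\,\Psi_-^{-1}\sigma_2\Psi_-\,dx',\qquad X:=S^{-1}S_t=-\frac i4\int F\,\Psi_-^{-1}\sigma_2\Psi_-\,dx.\tag{2.4}$$
With the bilinear dot product, this gives
$$r_t=\frac1{4a^2}\int Fe^{-i\Theta}\,m_+^{(2)}\!\cdot m_+^{(2)}\,dx,\qquad\tilde r_t=\frac1{4a^2}\int Fe^{i\Theta}\,m_-^{(1)}\!\cdot m_-^{(1)}\,dx.\tag{2.5}$$
Splitting $F$ in these formulas gives decompositions $X=X^{\rm loc}+X^{\rm far}$ and $r=r^{\rm loc}+r^{\rm far}$, and likewise for $\tilde r$. Each piece vanishes at $t=1$.

**Lemma 2.** (a) *For $\operatorname{Im}\lambda\ge0$, the vectors $m_-^{(1)},m_+^{(2)}$ have norm at most $1$. The matrix they form tends to $I$ as $\lambda\to\infty$ and to $e^{iu\sigma_2/2}$ as $\lambda\to0$.*

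(b) *For $|x|\le t$, the matrices $\Psi_\pm$ and $S$ are of type $t$.*

(c) *For every $k$ we have $|b|\le C_kt\cosh^{-k}\theta$.*

*The constants in* (b) *and* (c) *depend only on uniform bounds for the derivatives of $u$.*

*Proof.* For $|\lambda|\ge1$, the Volterra equation for $m_-^{(1)}$ has the bounded kernel $\operatorname{diag}(1,e^{i\xi(x-x')})$. Its potential is bounded, with diagonal part $O(1/\lambda)$. Integration by parts gives the limit at infinity, and $m_+^{(2)}$ is treated in the same way. The limit at zero follows from (2.2) and (2.3). The maximum principle completes (a).

Part (b) follows by differentiating $\Psi_x=U\Psi$ in $\theta$ and using unitarity.

For (c), let $\theta$ be large and positive. The quotient $q=\Psi_{-,21}/\Psi_{-,11}$ solves
$$q_x=U_{21}+(U_{22}-U_{11})q-U_{12}q^2,\qquad U_{22}-U_{11}=i\lambda/2+O(1/\lambda).$$
This equation has a formal solution $\sum_{j\geq1}q_j\lambda^{-j}$. Its coefficients are determined recursively without integration, and they vanish outside the support of $u$. A suitable truncation solves the equation up to $O(\lambda^{-k})$. The flow is an isometry of the Riemann sphere, so $q$ stays within spherical distance $O(t\lambda^{-k})$ of this truncation. Now take $x=t$. ∎

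## 3. Estimates for the inverse problem

In this section we assume that $|a|\ge c_0/2$ for $\operatorname{Im}\lambda\geq0$.

### 3.1. The reconstruction formula

Fix $(t,x)$ and any $y\in\mathbb R$. Put $n=-\frac1\pi\log|a|$ for real $\theta$. For $0<\kappa<\pi$, define
$$d(z)=\exp\Big(i\int_{-\infty}^y\frac{n(\theta')\,d\theta'}{\sinh(\theta'-z)}\Big),\qquad\mathcal M=\Big(\frac{m_-^{(1)}}d,\ \frac{d\,m_+^{(2)}}a\Big).$$
The imaginary part of $1/\sinh(\theta'-z)$ is positive and has integral $\pi$. Hence $c_0/2\le|d|\le1$. On the real axis, $|d|=|a|$ for $\theta<y$ and $|d|=1$ for $\theta>y$. Also $d\to1$ as $|\theta|\to\infty$. The matrix $\mathcal M$ is holomorphic, is bounded in terms of $A$, and has determinant $1$.

Let $\Omega_\pm=\{0<\kappa<\min(1,\pm(\theta-y))\}$ and $\Omega=\Omega_+\cup\Omega_-$. Choose $C^1$ extensions $r_+$ of $r$ to $\overline{\Omega_+}$ and $r_-$ of $\tilde r$ to $\overline{\Omega_-}$. Set
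$$W=1_{\Omega_+}r_+d^2e^{i\Theta}\sigma_++1_{\Omega_-}r_-(a/d)^2e^{-i\Theta}\sigma_-,\qquad N=\mathcal M(I-W).$$
Let $\mu$ be the total variation measure of $\bar\partial W$ in $\kappa>0$. It consists of an area part, a part on the two *segments* $\kappa=|\theta-y|\le1$, and a part on the line $\kappa=1$. For the extensions we use, $\mu$ has finite mass $\|\mu\|$, and $W$ is bounded and vanishes as $|\theta|\to\infty$.

On the real axis, $\Psi_-=\Psi_+S$ gives
$$N=m_-d^{-\sigma_3}\quad(\theta>y),\qquad N=m_+(a/d)^{\sigma_3}\quad(\theta<y).\tag{3.1}$$
Both matrices lie in $SU(2)$. We extend $N$ from $0<\kappa\le\pi/2$ to the cylinder $\mathbb C/2\pi i\mathbb Z$ by
$$N(\bar z)=\sigma_2\overline{N(z)}\sigma_2,\qquad N(z+i\pi)=\sigma_2N(z)\sigma_2.$$
By (2.2) and (3.1), this creates no jumps. Thus $|\bar\partial N|$ is bounded by a multiple of $\mu$ and its reflections. The Cauchy–Pompeiu formula and Lemma 2(a) give
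$$N(z)=I+\frac1\pi\iint\frac{\bar\partial N(z')}{e^{z-z'}-1},\qquad e^{iu\sigma_2/2}=I-\frac1\pi\iint\bar\partial N.\tag{3.2}$$

Let $\mathbb D=\{|z-y|<\frac12\}$. Let $\chi\in C_c^\infty(\mathbb D)$ be radial about $y$ and equal to $1$ for $|z-y|\le\frac14$. Put
$$\Gamma=\frac1\pi\iint\chi\,\bar\partial N=-\frac1\pi\iint(N-I)\,\bar\partial\chi.\tag{3.3}$$
The corresponding integral near $y+i\pi$ is $\sigma_2\Gamma\sigma_2=\bar\Gamma$. Therefore, with constants depending only on $A$,
$$|u|\lesssim\|\mu\|,\qquad|\sin(u/2)+2\operatorname{Re}\Gamma_{12}|\lesssim\mu\{|z-y|\ge\tfrac14\}.\tag{3.4}$$
Formula (3.2) also gives $\|N-I\|_{L^{2-\gamma}(\mathbb D)}\lesssim\|\mu\|$. So, if $|W|\lessapprox1$ and $\|\mu\|\lessapprox t^{-1/2}$, then
$$\|N-I\|_{L^2(\mathbb D)}^2\lessapprox t^{-1}.\tag{3.5}$$

### 3.2. The stationary phase estimate

**Lemma 3.** *For $j=1,2$, let $N_j=\mathcal M_j(I-W_j)$ in the upper half of $\mathbb D$. Suppose that $\mathcal M_j$ is bounded and holomorphic with determinant $1$, and that $W_j$ has the same triangular form as $W$. Suppose that $N_j\in SU(2)$ on the real axis, and extend $N_j$ by reflection. Then the integrals (3.3) satisfy*
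$$|\Gamma_1-\Gamma_2|\lesssim\int_{\mathbb D\cap\{\kappa>0\}}|\bar\partial(W_1-W_2)|+\sum_j\|N_j-I\|^2_{L^2(\mathbb D)}.$$

*Proof.* We have $N_1N_2^{-1}=\mathcal M_1(I-W_1+W_2)\mathcal M_2^{-1}$. So the first term on the right bounds $\iint(N_1N_2^{-1}-I)\bar\partial\chi$. Now use
$$N_1N_2^{-1}-I=(N_1-N_2)+(N_1-N_2)(N_2^{-1}-I),\qquad|N_2^{-1}-I|=|N_2-I|.\qquad∎$$

We use the parabolic cylinder model of [6], in the focusing form given in [2, Appendix A]. Let $p\in\mathbb C$ and $\nu=\frac1{2\pi}\log(1+|p|^2)$. There is a bounded matrix $Y(\zeta)$ on the plane with the structure described in Lemma 3, whose triangular part is
$$W^0=1_{\{0<\arg\zeta<\frac\pi4\}}\,p\,\zeta^{2i\nu}e^{i\zeta^2/2}\sigma_++1_{\{\frac{3\pi}4<\arg\zeta<\pi\}}\frac{\bar p}{1+|p|^2}\zeta^{-2i\nu}e^{-i\zeta^2/2}\sigma_-.$$
It satisfies $Y=I+Y_1(p)/\zeta+O(\zeta^{-2})$. The matrix $Y_1(p)$ is off-diagonal, with
$$(Y_1)_{12}=-\overline{(Y_1)_{21}}=\sqrt\nu\,e^{i\arg p+i\phi(\nu)}$$
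for a real function $\phi$. All bounds are uniform for bounded $p$.

**Lemma 4.** *Let $(t,x)=\rho(\cosh y,\sinh y)$, with $\rho\ge1$ and $y$ in a fixed compact set. Use the extensions $r^e,\tilde r^e$ in $\mathbb D$, and assume (3.5). Let $S_0\in SU(2)$, and write $a_0,r_0,\nu$ for its values of $a,r,n$. Suppose that $|a_0|\ge c_0/2$ and*
$$|S(t,\theta)-S_0|\le\eta\,w(\sqrt\rho\,|\theta-y|),\qquad w(s)=s^{1/4}+s^{-1/4}.\tag{3.6}$$
*Then*
$$|\Gamma-\rho^{-1/2}Y_1(p)|\lesssim\eta t^{-1/2}+t^{-3/4}+\iint_{\mathbb D\cap\Omega}(\mathcal Dr+\mathcal D\tilde r)e^{-|\operatorname{Im}\Theta|},$$
*where*
$$p=r_0e^{i(\rho-\nu\log4\rho+2\mathcal J)},\qquad\mathcal J=\int_{-\infty}^y\frac{n(t,\theta)-\nu}{\sinh(\theta-y-\rho^{-1/2})}\,d\theta.$$

*Proof.* Put $\zeta=\sqrt\rho\,(z-y)$ and apply Lemma 3 to $N$ and $Y(\zeta)$. The model satisfies (3.5), and its integral (3.3) is $\rho^{-1/2}Y_1+O(1/\rho)$. The area part of $\bar\partial(W-W^0)$ gives the last error term.

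It remains to consider the segments. We have
$$d(z)=\Big(\tanh\frac{z-y}2\Big)^{i\nu}\exp\Big(i\int_{-\infty}^y\frac{n(\theta')-\nu}{\sinh(\theta'-z)}\,d\theta'\Big).$$
On the segments, the last integral differs from $\mathcal J$ by at most
$$C\eta\int_0^\infty\frac{(1+|\zeta|)\,w(s)}{(s+|\zeta|)(s+1)}\,ds\lesssim\eta\,w(|\zeta|).$$
The functions $r^e$ and $\tilde r^e$ differ there from their values for $S_0$ by $O(\eta w(|\zeta|))$. The Poisson formula gives $|a-a_0|\lesssim\eta w(|\zeta|)+|z-y|$. Finally, $\Theta=\rho\cosh(z-y)=\rho+\zeta^2/2+O(|\zeta|^4/\rho)$. Hence
$$|W-W^0|\lesssim\big(\eta w(|\zeta|)+\rho^{-1/2}\big)e^{-c|\zeta|^2}$$
on the segments. Integrating this bound proves the lemma. ∎

## 4. The self-similar dynamics

Let $\nu_0\geq0$ be bounded, and let $g\in\mathbb C$ satisfy $|g|=A\nu_0$. For $t\geq 1$ and $|k|\le1$, define $R(t,k)\in SU(2)$ by
$$\partial_tR=RX_0,\qquad R(1,k)=I,\qquad X_0(t,k)=g\,t^{-1-2i\nu_0}e^{ikt}\sigma_+-\text{h.c.}$$
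Here h.c. denotes the Hermitian conjugate of the preceding term. Later $k$ will be the detuning $2-\omega$.

**Lemma 5.** *We have*
$$|R_{11}(t,0)|^2=1-\frac{A^2}{1+A^2}\sin^2\big(\nu_0\sqrt{1+A^2}\log t\big)\ge c_0^2,\tag{4.1}$$
$$|R(t,k)-R(\min(t,|k|^{-1}),0)|+|k\partial_kR|+|t\partial_tR|\lesssim\nu_0.\tag{4.2}$$

*Proof.* Differentiation verifies
$$R(t,0)=\exp\big((g\sigma_+-\bar g\sigma_--i\nu_0\sigma_3)\log t\big)\,t^{i\nu_0\sigma_3},$$
which gives (4.1).

Next, $\int_1^{1/|k|}|X_0(s,k)-X_0(s,0)|\,ds\lesssim\nu_0$. For $t>1/|k|$, one integration by parts gives $|\int_{1/|k|}^tRX_0\,ds|\lesssim\nu_0$. Together with unitarity, these bound the first term in (4.2).

Let $\Phi_\pm\in SU(2)$ solve $\Phi_\pm'(\tau)=\Phi_\pm(\tau)X_0(\tau,\pm1)$ for $\tau>0$. For $\pm k>0$, uniqueness gives the self-similar representation
$$R(t,k)=|k|^{i\nu_0\sigma_3}\,\Phi_\pm(|k|)^{-1}\Phi_\pm(|k|t)\,|k|^{-i\nu_0\sigma_3}.$$
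Since $|\tau\Phi_\pm'|\lesssim\nu_0$, the derivative bounds follow. ∎

In particular, $|R(t,k)-R(t,k')|\lesssim\nu_0(1+|\log|k/k'||)$. From now on we regard $R=R(t,2-\cosh\theta)$ as a function on $J_*=[\theta_*-\frac15,\theta_*+\frac15]$. It is of type $t$, and
$$\mathcal DR(z)\lesssim\nu_0/|z-\theta_*|\qquad\text{for }|\theta-\theta_*|\le\tfrac1{10}.\tag{4.3}$$
To see this, use the derivative bound when $|\theta-\theta_*|\ge\kappa$ and the logarithmic bound otherwise.

## 5. Bootstrap and basic estimates

### 5.1. Reduction to estimates for $S$

Our bootstrap hypotheses are
$$|u(t,x)|\le Mt^{-1/2},\qquad|a(t,\lambda)|\ge c_0/2\quad(\operatorname{Im}\lambda\ge0),\qquad1\le t\le T_*.\tag{5.1}$$
Implicit constants may depend on $M$, but not on $\epsilon$ or $T_*$. We allow $T_*=\infty$, in which case values at $T_*$ are limits. Under (5.1) we have $|S_t|\lesssim\|F\|_{L^1}\lesssim1/t$.

**Theorem 6.** *Assume (5.1). Then the constants in Lemma 2 are uniform in time. For $T'\le T_*$,*
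$$|[S]_T|\lessapprox T^{-5/16}(1+|\omega-2|^{-1}),\tag{5.2}$$
$$\big\|1_{\{||\theta|-\theta_*|\ge1/20\}}[S]_T\big\|_2\lessapprox T^{-9/16}.\tag{5.3}$$
*Let $\nu_0=n(T_*,0)$. There is $g$ with $|g|=A\nu_0$ such that $G=SR^{-1}$ satisfies*
$$\|[G]_T\|_{L^2(J_*)}\lessapprox T^{-17/32}.\tag{5.4}$$

By (2.3), there is a corresponding factorization on $-J_*$, with the same $\nu_0$ and $A$. We assume Theorem 6 until Section 5.4, where its proof begins.

**Corollary 7.** (a) *We have $\|S(t)-S(T_*)\|_1\lesssim t^{-1/4}$. Locally uniformly in $y\ne\pm\theta_*$, (3.6) holds with $S_0=S(T_*,y)$ and $\eta\lesssim t^{-1/8}$. For this choice, $\mathcal J=\mathcal J_*(y)+O(t^{-1/8})$ with $\mathcal J_*$ independent of $t$.*

(b) *Off $\pm J_*$ we have $|b|\lesssim\epsilon^\delta\cosh^{-2}\theta$. On $J_*$ we have $\nu_0+|G-I|\lesssim\epsilon^\delta$.*

(c) *There is $H\geq0$ such that*
$$\mathcal Dr+\mathcal D\tilde r\lesssim H+\nu_0\sum_\pm\frac{1_{\pm J_*}(\theta)}{|z\mp\theta_*|},\qquad\|\cosh\theta\,H(\cdot+i\kappa)\|_{L^2(\mathbb R)}\lesssim\kappa^{-12/25}.$$

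*Part* (a) *does not use (5.3) or (5.4).*

*Proof.* In each part we sum over dyadic $T$.

(a) The first claim follows from (5.2) and $|[S]_T|\le2$. By (2.1) with $p=\infty$,
$$|S(t,\theta)-S(T_*,y)|\lesssim|\theta-y|^{1/4}+t^{-1/4}.$$
This gives (3.6). Replacing $n(t)$ by $n(T_*)$ in $\mathcal J$ costs $O(t^{-1/4}\log t)$. Dropping $\rho^{-1/2}$ from the kernel then costs $O(t^{-1/8})$.

(b) Off $\pm J_*$ we have $|[b]_T|\lessapprox\min(\epsilon T,T^{-5/16},T\cosh^{-k}\theta)$ for every $k$. This bounds $b$, and hence $\nu_0$. By (5.4), (2.1) and the Sobolev inequality, $|[G]_T|\lessapprox T^{-1/32}$. Also $|[G]_T|\lesssim\epsilon T+\nu_0$. These two estimates bound $G-I$.

(c) For $||\theta|-\theta_*|\ge\frac1{10}$, interpolate (5.3) with Lemma 2(c) and apply (2.1) to $[r]_T$ and $[\tilde r]_T$. For $|\theta-\theta_*|\le\frac1{10}$, we have $\mathcal Dr+\mathcal D\tilde r\lesssim\mathcal DG+\mathcal DR$, and we use (5.4) and (4.3). The worst resulting exponent of $\kappa^{-1}$ is $\frac{15}{32}+C\gamma<\frac{12}{25}$. ∎

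### 5.2. The bootstrap argument

By Corollary 7(b) and Lemma 5, $|a|\ge c_0-C\epsilon^\delta$ for real $\lambda$. Since $a$ has no zeros in the upper half-plane, the same bound holds there. This improves the second hypothesis in (5.1).

For the first hypothesis we may assume $|x|\le t-1$, so that $\rho\ge\sqrt t$. Take $\tanh y=x/t$ and the extensions $r^e,\tilde r^e$. On $\Omega_\pm$,
$$\pm\operatorname{Im}\Theta=\rho|\sinh(\theta-y)|\sin\kappa\gtrsim\rho\kappa^2+t\kappa|\tanh\theta-\tanh y|.$$
For small $\epsilon$ we have $|b|\le C\cosh^{-2}\theta$ with an absolute constant. The segments therefore contribute at most $C_A\rho^{-1/2}\cosh^{-2}y\le C_At^{-1/2}$ to $\|\mu\|$. The line $\kappa=1$ contributes $O(1/t)$.

Since $\int e^{-ct\kappa|\tanh\theta-\tanh y|}\cosh^{-2}\theta\,d\theta\lesssim(t\kappa)^{-1}$, Cauchy–Schwarz gives
$$\iint_\Omega He^{-|\operatorname{Im}\Theta|}\lesssim\int_0^1\kappa^{-12/25}(t\kappa)^{-1/2}e^{-c\rho\kappa^2}d\kappa\lesssim t^{-1/2}\rho^{-1/100}.\tag{5.5}$$
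For the self-similar term with $|y\mp\theta_*|\le1$, we use Hölder's inequality with exponents $\frac43$ and $4$:
$$\nu_0\iint_\Omega\frac{1_{\pm J_*}e^{-|\operatorname{Im}\Theta|}}{|z\mp\theta_*|}\lesssim\nu_0\int_0^1\kappa^{-1/4}(t\kappa)^{-1/4}e^{-ct\kappa^2}d\kappa\lesssim\nu_0t^{-1/2}.\tag{5.6}$$
If $y$ stays away from $\pm\theta_*$, the left side is $O(t^{-1}\log t)$. Indeed, near $\theta=\pm\theta_*$ the exponential is at most $e^{-ct\kappa}$, and elsewhere the denominator is bounded below.

By (3.4), we conclude that
$$|u|\le\big(C_A'+C_M\epsilon^\delta+C_Mt^{-\delta}\big)t^{-1/2},$$
where $C_A'$ depends only on $A$. Take $M=4C_A'$. For small $\epsilon$ and $t\ge t_1(M)$, this gives $|u|\le\frac M2t^{-1/2}$. For $t\le t_1(M)$ the same bound follows from $|u|\lesssim\epsilon$.

The quantities in (5.1) are continuous in $t$, uniformly in $x$ and $\lambda$; for $a$, use (2.4) and the maximum principle. The hypotheses hold initially. Hence they hold for all time, which proves (1.2).

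### 5.3. Verifying the asymptotics

Now take $T_*=\infty$. The estimates just proved give (3.5). They also show that the error in the second part of (3.4) is bounded by the area part of $\mu$ plus $O(1/t)$.

For $y\ne\pm\theta_*$, apply Lemma 4 with Corollary 7(a). This gives (1.3), with $|f_\infty(y)|^2=16\,n(\infty,y)$. In particular, our two definitions of $\nu_0$ agree. Formula (1.4) is proved in Section 6.3.

For $y=\theta_*$, take $S_0=R(\sqrt t,0)$, the value at $k=0$. By Corollary 7(b) and (4.2),
$$|S(t,\theta)-S_0|\lesssim\epsilon^\delta\big(1+|\log(\sqrt t\,|\theta-\theta_*|)|\big)\qquad\text{on }J_*.$$
So (3.6) holds with $\eta\lesssim\epsilon^\delta+t^{-1/8}$. The same $S_0$ serves at all times $s\in[t,t+4\pi]$. On this interval $\rho=s/2$, while $\mathcal J$ and $\log\rho$ vary by $O(t^{-1}\log t)$.

Lemma 4, (4.1), (5.5) and (5.6) now give (1.5) for $t\ge1/\epsilon$. For $t\le1/\epsilon$, both $t^{1/2}u$ and $\mathcal A(t)$ are $O(\epsilon^\delta)$. The other ray follows by reflection.

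### 5.4. Basic estimates

We begin the proof of Theorem 6, assuming only (5.1).

**Lemma 8.** *Every space-time derivative of $u$ is $\tilde O(t^{-1/2})$.*

*Proof.* Let $e_k=\|u\|_{H^{k+1}}+\|u_t\|_{H^k}$. Wave numbers $|\xi|\le1$ are controlled by the energy. For $|\xi|\ge1$, use Duhamel's formula for $u_{tt}-u_{xx}+u=F^{\rm loc}+u^3/6$. By Plancherel's theorem in the variable $\sqrt{1+\xi^2}$, the localized source contributes at most $C\|\partial_x^kF^{\rm loc}\|_{L^1_xL^2_t}$. Thus
$$e_k(t)\lesssim1+\Big(\int_1^te_{k-1}^2\frac{ds}s\Big)^{1/2}+\int_1^te_{k-1}\frac{ds}s,$$
and so $e_k\lesssim(1+\log t)^k$. Interpolate with (5.1), using the equation to bound the higher time derivatives. ∎

This makes the constants in Lemma 2 uniform. By the local theory in $C^k$, Lemma 8 remains valid up to time $T_*+2\pi$.

**Lemma 9.** *The quintic source satisfies*
$$|X^{\rm far}|\lesssim\epsilon^2t^{-3/2},\qquad\|X^{\rm far}\|_2\lessapprox\epsilon t^{-7/4},\qquad\|X^{\rm far}\|_1\lessapprox t^{-29/16}.$$

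*Proof.* The first bound follows from $\|u^5\|_{L^1}\lesssim\epsilon^2t^{-3/2}$. For the others we may take $\theta\ge0$. Let $P=E^{-1}\Psi_-$, so that $|P_x|\lessapprox t^{-1/2}$. Up to unimodular factors, the entries of $X^{\rm far}$ are sums of integrals $\int F^{\rm far}e^{\pm i\xi x}\Pi\,dx$, where $\Pi$ is a polynomial in the entries of $P$.

Let $K$ be an interval of length $l$ with left endpoint $x_K$. Writing $\Pi(x)-\Pi(x_K)=\int_{x_K}^x\Pi_x$ and using Minkowski's inequality and Plancherel's theorem, we obtain
$$\Big\|\int_Kfe^{\pm i\xi x}dx\Big\|_2\lesssim\|f\|_{L^2(K)},\qquad\Big\|\int_Kfe^{\pm i\xi x}(\Pi-\Pi(x_K))\,dx\Big\|_2\lessapprox lt^{-1/2}\|f\|_{L^2(K)}.\tag{5.7}$$
If $l\ge t^{1/2}$, subdivision into intervals of length about $t^{1/2}$ gives
$$\Big\|\int_Kfe^{\pm i\xi x}\Pi\,dx\Big\|_2\lessapprox l^{1/2}t^{-1/4}\|f\|_{L^2(K)}.\tag{5.8}$$
The second bound follows by taking $l=2t$, since $\|F^{\rm far}\|_{L^2}\lesssim\epsilon t^{-2}$.

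The diagonal coefficients in the equation for $P$ are $O(1/t)$. Applying (5.8) to the off-diagonal ones gives
$$\|P(x)-P(x')\|_2\lessapprox t^{-1/8}\qquad\text{if }|x-x'|\le t^{5/8}.$$
Divide $[-t,t]$ into intervals $K$ of length about $t^{5/8}$, and divide these into intervals $K'$ of length about $t^{3/8}$. On $K'$ write
$$\Pi=\Pi(x_K)+\big(\Pi(x_{K'})-\Pi(x_K)\big)+\big(\Pi-\Pi(x_{K'})\big).$$
Use (5.7) and $|F^{\rm far}|\lesssim t^{-5/2}$, together with Cauchy–Schwarz in $\theta$ for the middle term. This gives
$$\|X^{\rm far}\|_1\lessapprox t^{-3/2}\big(t^{-5/16}+t^{-1/8}t^{-3/16}+t^{3/16}t^{-1/2}\big)\lesssim t^{-29/16}.\qquad∎$$

## 6. The solution near the origin

Throughout this section $4L\le t\le T_*$ and $|x|\le L$. We take $y=0$ in Section 3.1.

### 6.1. An outgoing extension

**Lemma 10.** *There are extensions $r_\pm$, independent of $x$, for which $|W|\lessapprox(1+t\kappa|\theta|)^{-1}$ and*
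$$\|\mu\|\lessapprox\epsilon^{9/10}t^{-1/2}+\int_1^t\frac{\|F^{\rm loc}(s)\|_{L^1}}{(1+t-s)^{1/2}}\,ds\lessapprox t^{-1/2},\tag{6.1}$$
$$\int\min(1,|z|)\,d\mu\lessapprox t^{-13/16}.\tag{6.2}$$
*On the real axis,*
$$\|N-I\|_2\lessapprox t^{-1/4},\qquad\Big\|N-I-\frac\Gamma{e^\theta-1}+\frac{\bar\Gamma}{e^\theta+1}\Big\|_{L^2(J_*)}\lessapprox t^{-3/4}.\tag{6.3}$$

*Proof.* We treat $\Omega_+$. The same argument applies to $\Omega_-$, using the second formula in (2.5). Let $\chi_0$ be a cutoff supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $\Lambda=2t^\gamma$ and $\chi_\Lambda=\chi_0(\cosh\theta/\Lambda)$. By (2.5), $r^{\rm loc}$ is holomorphic for $0<\kappa<\pi$. Define
$$r_+=\chi_\Lambda\,\chi_0(\tfrac12\kappa\cosh\theta)\,r^{\rm loc}(z)+f^e,\qquad f=\chi_\Lambda r^{\rm far}+(1-\chi_\Lambda)r.$$

If $|x'|\le L$, $s\le t$ and $\kappa\cosh\theta\le4$, then
$$\operatorname{Im}\big(\Theta(t,x)-\Theta(s,x')\big)\ge c(t-s)\kappa\theta-8L.$$
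By Lemma 2(a), it follows that
$$|r^{\rm loc}e^{i\Theta}|\lesssim\int_1^t\|F^{\rm loc}(s)\|_{L^1}e^{-c(t-s)\kappa\theta}ds\lessapprox(1+t\kappa\theta)^{-1}.\tag{6.4}$$

Interpolate $|b|\lesssim\epsilon t$ with Lemma 2(b),(c). This shows that $(1-\chi_\Lambda)r$ and its derivative are $O(\epsilon^{9/10}(t\cosh\theta)^{-10})$. We estimate $r^{\rm far}$ by Lemma 9 and (2.1), and sum over dyadic times. The result is
$$|f|\lesssim\epsilon^{9/10},\qquad\|\mathcal Df(\cdot+i\kappa)\|_{L^2(\mathbb R)}\lessapprox\epsilon^{9/10}\kappa^{-1/4},\qquad\|\mathcal Df(\cdot+i\kappa)\|_{L^1(\mathbb R)}\lessapprox\kappa^{-3/16}.$$
Also $|e^{i\Theta}|\lesssim e^{-ct\kappa\sinh\theta}$ on $\Omega_+$. The bound for $W$ follows.

Up to factors $\tilde O(1)$, the measure $\mu$ is now bounded by the sum of four terms:

1. the density $(1+t\kappa^2)^{-1}$ on the segment;
2. a mass $1/t$ on the line $\kappa=1$;
3. the area density $(1+t\kappa)^{-1}$ on $\{2\le\cosh\theta\le2\Lambda\}$, coming from the cutoffs;
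4. the area density $\mathcal Df\,e^{-ct\kappa\theta}$.

The mass of the last term is
$$\lessapprox\epsilon^{9/10}\int_0^1\kappa^{-1/4}(t\kappa)^{-1/2}d\kappa\lesssim\epsilon^{9/10}t^{-1/2}.$$
For the other three terms, keep the integral form of (6.4) and integrate in $\kappa$ first. This proves (6.1).

With the weight $\min(1,|z|)$, the first three terms contribute $\tilde O(1/t)$. The fourth contributes
$$\lessapprox\int_0^1\kappa^{-3/16}(1+t\kappa)^{-1}d\kappa\lesssim t^{-13/16}.$$
This proves (6.2).

For (6.3), use (3.2), whose kernel is the Cauchy kernel plus a bounded function. On the curves we use $\|(\cdot-z')^{-1}\|_{L^2(\mathbb R)}\lesssim|\operatorname{Im}z'|^{-1/2}$. For the area terms we use the $L^2$ boundedness of the Cauchy transform from each horizontal line to $\mathbb R$. This gives
$$\|N-I\|_2\lessapprox\|\mu\|+\int_0^1\Big(\frac{\kappa^{-1/2}}{1+t\kappa^2}+\frac1{1+t\kappa}+\kappa^{-1/4}e^{-ct\kappa^2}\Big)d\kappa\lessapprox t^{-1/4}.$$
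By the same argument, the part of $\mu$ in $|z'|\ge\frac14$ contributes
$$\lessapprox t^{-13/16}+\int_0^1\kappa^{-1/4}e^{-ct\kappa}d\kappa\lesssim t^{-3/4}.$$
Finally, let $z\in J_*$. In the integrals of $\chi\bar\partial N$ and of its translate by $i\pi$, replace the kernel by its values at $z'=0$ and $z'=i\pi$. The error is controlled by (6.2), and (6.3) follows. ∎

### 6.2. Slow modulation

Define $B(t)=\frac1\pi\int_t^{t+2\pi}e^{-is}u(s,0)\,ds$, so that $|B|\lessapprox t^{-1/2}$.

**Lemma 11.** *For $|x|\le L$, each of the following is $\tilde O(t^{-13/16})$:*
$$u-\operatorname{Re}(e^{it}B),\quad u_t-\operatorname{Re}(ie^{it}B),\quad u_x,\quad B',\quad e^{it}B+4\Gamma_{12}(t,0),\quad\Gamma(t,x)-\Gamma(t,0).$$

*Proof.* Fix $t$, and let $v$ solve the unforced sine-Gordon equation with the same data as $u$ at time $t$. On $[t,t+2\pi]$ we have $u-v=\tilde O(1/t)$. The scattering matrix of $v$ is the constant $S(t)$.

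For $0\le h\le2\pi$, apply Section 3.1 to $v$ at $(t+h,x)$, with the extensions from Lemma 10. The bounds for $W$ and $\mu$ are unchanged, because $|e^{\pm i\omega h}|\le1$ on $\Omega_\pm$. Compared with the point $(t,0)$, the entries of $W$ in $\mathbb D$ are multiplied by the holomorphic factors $e^{\pm i(\omega h-\xi x)}=e^{\pm ih}+O(|z|)$.

We compare with $e^{ih\sigma_3/2}N(t,0)e^{-ih\sigma_3/2}$. Lemma 3, (3.5) and (6.2) give
$$\Gamma^v(t+h,x)=e^{ih\sigma_3/2}\Gamma(t,0)e^{-ih\sigma_3/2}+\tilde O(t^{-13/16}).$$
Hence, by (3.4),
$$u(t+h,x)=-4\operatorname{Re}\big(e^{ih}\Gamma_{12}(t,0)\big)+\tilde O(t^{-13/16}).$$
By interpolation with Lemma 8, this expansion may be differentiated once in $h$ or $x$. All the claims follow, since $\pi B'=e^{-it}(u(t+2\pi,0)-u(t,0))$. ∎

### 6.3. The amplitude at zero frequency

We now prove (1.4), which is not used in the proof of Theorem 6. For $t\le\epsilon^{-10}$, the implicit factor in (6.1) is at most $\epsilon^{-1/20}$. A continuity argument based on (3.4) and (6.1) therefore gives
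$$|u|\le\epsilon^{4/5}t^{-1/2}\qquad\text{for }|x|\le L,\ t\le\epsilon^{-10}.$$
Hence $\int_L^{\epsilon^{-10}}\|F\|_{L^1}dt\lesssim\epsilon^{3/2}$. Using (5.2) at later times, we find $S(\infty)=S(L)+O(\epsilon^{3/2})$ at $\theta=0$. The first Volterra iterate at time $L$ gives
$$|b|=\frac\epsilon4\Big|\int(u_0+iu_1)\,dx\Big|+O(\epsilon^2).$$
Since $|f_\infty(0)|^2=-\frac8\pi\log(1-|b(\infty,0)|^2)$, formula (1.4) follows.

## 7. The nonresonant frequencies

We prove (5.2) and (5.3). We may assume $\theta\ge0$ and $T\ge4L$. All time integrals below are over $[T,T']$. Since $S_t=SX=O(1/t)$, integration by parts shows that it suffices to prove these bounds for $\int X\,dt$, uniformly in $T'$.

### 7.1. Reduction to three integrals

Let $Z_j=(\Psi_-^{-1}\sigma_j\Psi_-)(t,-L)$ for $j=+,-,3$. We write $\ell$ for any scalar of the form
$$c_1e^{it}B+c_2e^{-it}\bar B+\tilde O(t^{-13/16}),$$
where $c_1,c_2$ are bounded functions of $(x,\theta)$. By Lemma 11, the off-diagonal entries of $U$ and $V$ have this form for $|x|\le L$. At $x=-L$, the integral in the first formula of (2.4) is $O(t^{-3/2})$. Therefore
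$$Z_+'=-i\omega Z_++\ell Z_3+\tilde O(1/t),\qquad Z_3'=\tilde O(t^{-1/2}).\tag{7.1}$$
Integrating the $x$-equation from $-L$ gives, in the same way,
$$\Psi_-^{-1}\sigma_+\Psi_-=e^{i\xi(x+L)}Z_++\ell Z_3+\tilde O(1/t),\qquad|x|\le L.$$

Put $B_2=\overline{B_{-2}}=B^2/4$ and $B_0=|B|^2/2$. By Lemma 11,
$$F^{\rm loc}=\alpha\sum_{m=0,\pm2}e^{imt}B_m+F^{\rm rem},\qquad|F^{\rm rem}|+|B_m'|\lessapprox t^{-21/16}.$$
For $m=0,\pm2$, the main terms of $e^{imt}B_m\ell$ have odd frequency. Integration by parts, using the bounds for $B'$ and $Z_3'$, gives
$$\int e^{imt}B_m\,\ell\,Z_3\,dt=\tilde O(T^{-13/16}).\tag{7.2}$$
The same bound holds with $\sigma_3$ in place of $Z_3$.

Insert $\sigma_2=-i\sigma_++i\sigma_-$ into (2.4). We obtain
$$\int X\,dt=\Big(-\frac14e^{i\xi L}\hat\alpha(-\xi)\sum_mI_m-\frac14I^{\rm rem}\Big)-\text{h.c.}+\int X^{\rm far}dt+\tilde O(T^{-13/16}),\tag{7.3}$$
where
$$I_m=\int e^{imt}B_mZ_+\,dt,\qquad I^{\rm rem}=\iint F^{\rm rem}e^{i\xi(x+L)}Z_+\,dx\,dt.$$
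Differentiating $e^{imt}B_mZ_+$ and using (7.1) and (7.2), we also find
$$(m-\omega)I_m=i\int e^{imt}B_m'Z_+\,dt+\tilde O(T^{-13/16}).\tag{7.4}$$
Since $\omega\ge1$, the divisor can be small only for $m=2$. Taking absolute values in (7.3) and (7.4), and using Lemma 9, proves (5.2).

### 7.2. The $L^2$ estimate

**Lemma 12.** *If $|f(t)|\le1$, then $\|\int fZ_+\,dt\|_2\lessapprox T^{3/4}$ on $\theta\geq0$.*

*Proof.* The interval $0\le\theta\le T^{-1/2}$ contributes $O(T^{3/4})$. For $\theta>0$, formula (3.1) at $x=-L$ gives
$$Z_+=E^{-1}d^{-\sigma_3}N^{-1}\sigma_+N\,d^{\sigma_3}E=d^{-2}e^{-i\omega t-i\xi L}\sigma_++O(|N-I|).\tag{7.5}$$
By (6.3), the error term contributes $\tilde O(T^{3/4})$.

For $\theta\ge T^{-1/2}$ we have $d\theta\le T^{1/2}d\omega$. So Plancherel's theorem bounds the $L^2$ norm of $\int fe^{-i\omega t}dt$ there by $CT^{3/4}$. In the same range, $|n_t|\lesssim1/t$ implies $|\partial_td|\lesssim t^{-1}\log t$. The factor $d^{-2}$ can therefore be inserted by integrating by parts in $t$. ∎

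Apply Lemma 12 to the right side of (7.4), and to $I^{\rm rem}$ for each fixed $x$. Since $\frac34-\frac{21}{16}=-\frac9{16}$, we obtain
$$\|I^{\rm rem}\|_2+\sum_m\|(m-\omega)I_m\|_2\lessapprox T^{-9/16}.\tag{7.6}$$
Together with (7.3) and Lemma 9, this proves (5.3).

## 8. The resonant frequency

### 8.1. The logarithmic phase of the source

We apply Lemma 4 at $x=y=0$, with $S_0=S(T_*,0)$. That lemma uses the extensions $r^e,\tilde r^e$, whereas Section 6 used different ones. For both choices, $|W|\lessapprox(1+t\kappa|\theta|)^{-1}$ on $\mathbb D\cap\Omega$. The two matrices $N$ thus differ by $\tilde O(1/t)$ in $L^1(\mathbb D)$ and by $\tilde O(t^{-1/2})$ in $L^2(\mathbb D)$. Hence (3.5) holds for both, and by (3.3) the two values of $\Gamma$ differ by $\tilde O(1/t)$.

By (5.3) and (2.1), the area term in Lemma 4 is
$$\lessapprox\int_0^1\kappa^{-7/16}(t\kappa)^{-1/2}e^{-ct\kappa^2}d\kappa\lesssim t^{-17/32}.$$
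Corollary 7(a) is available, since (5.2) has been proved. It follows that $\Gamma(t,0)$ is off-diagonal up to $\tilde O(t^{-17/32})$. With Lemma 11, we also obtain a constant $B_*$ such that
$$B(t)=B_*t^{-1/2-i\nu_0}+\tilde O(t^{-17/32}),\qquad|B_*|^2=16\nu_0.\tag{8.1}$$

### 8.2. Extraction of the self-similar factor

Write $\equiv$ for equality up to $\tilde O(T^{-17/32})$ in $L^2(J_*)$. By (7.3), (7.6) and Lemma 9,
$$\int X\,dt\equiv-\tfrac14e^{i\xi L}\hat\alpha(-\xi)I_2-\text{h.c.}$$
By (6.3), Lemma 11 and Section 8.1, we have $N(t,-L)\equiv I+Q$ for $t\in[T,T']$. Here $Q$ is off-diagonal, with entries of the form $\ell$. Since $[\sigma_+,Q]=Q_{21}\sigma_3$, the first identity in (7.5) gives
$$Z_+\equiv d^{-2}e^{-i\omega t-i\xi L}\sigma_++\ell\sigma_3.$$
We insert this into $I_2$, and use $\int|B_2|\,dt\lessapprox1$ and (7.2). The result is
$$\int X\,dt\equiv-\frac1{16}\hat\alpha(-\xi)\int d(t,\theta)^{-2}B(t)^2e^{i(2-\omega)t}dt\ \sigma_+-\text{h.c.}$$

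The function $d$ depends only on the values of $n$ on $\theta\le0$. By Corollary 7(a), we therefore have $\|d(t)-d(T_*)\|_{C^1(J_*)}\lesssim t^{-1/4}$. Define
$$g(\theta)=-\tfrac1{16}\hat\alpha(-\xi)\,d(T_*,\theta)^{-2}B_*^2.$$
By (8.1), the amplitude of the last time integral is $g(\theta)t^{-1-2i\nu_0}$, up to an error $f=\tilde O(t^{-33/32})$ in $C^1(J_*)$. Write $f(t,\theta)=f(t,\theta_*)+\int_{\theta_*}^\theta\partial_\theta f$. Minkowski's inequality and Plancherel's theorem give
$$\Big\|\int f(t,\theta)e^{i(2-\omega)t}dt\Big\|_{L^2(J_*)}\lessapprox T^{1/2}T^{-33/32}=T^{-17/32}.$$

Since $g(\theta)-g(\theta_*)=O(|2-\omega|)$, one integration by parts lets us replace $g(\theta)$ by $g=g(\theta_*)$, at a cost of $O(1/T)$. Because $|d|=1$ on $J_*$, (8.1) gives $|g|=A\nu_0$. We have shown that
$$\int_T^{T'}(X-X_0)\,dt\equiv0,$$
uniformly in $T'$.

Finally, $G_t=S(X-X_0)R^{-1}$, and both $S_t$ and $R_t$ are $O(1/t)$. A last integration by parts gives (5.4). This completes the proof of Theorem 6, and with it the proof of Theorem 1. ∎
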